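# Filtered deformations in positive characteristic satisfy a polynomial identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a filtered algebra over a field of characteristic $p>0$ satisfies a polynomial identity whenever its associated graded algebra is finitely generated and commutative. This answers a question of Etingof. It follows that, in characteristic zero, every semisimple Hopf action on a filtered quantization of a finitely generated commutative domain factors through a group action.

## 1. Introduction

Let $B=\bigcup_{n\ge0}F_n$ be a filtered algebra over an algebraically closed field of characteristic $p>0$, with $\operatorname{gr}B$ a finitely generated commutative domain. Etingof [Et, Question 1.1], following Cuadra, Etingof and Walton [CEW], asked whether $B$ must satisfy a polynomial identity (be *PI*). The analogue for formal deformations is false, as the relation $yx=(1+\hbar)xy$ shows.

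Apart from particular families, a positive answer was known in these cases:

- $B$ is generated in filtered degree one (from Jacobson's theorem on enveloping algebras; see [EW]);
- $B$ is an iterated Hopf Ore extension (Brown–Zhang [BZ]);
- $\operatorname{gr}B$ has Krull dimension at most two (Bell [Be]);
- $\operatorname{gr}B$ is a polynomial ring in three variables and the $F_n$ are finite-dimensional (Bell–Li [BL], 2026).

We answer the question in every dimension, under weaker hypotheses.

**Theorem A.** *Let $k$ be any field of characteristic $p>0$, and let $B=\bigcup_{n\ge0}F_n$ be a filtered $k$-algebra. Suppose that $\operatorname{gr}B$ is a finitely generated $k$-algebra that is commutative or, more generally, a finite module over its centre. Then $B$ is PI.*

**Corollary B.** *Let $k$ be algebraically closed, and let $B$ be a filtered $k$-algebra with $\operatorname{gr}B$ a finitely generated commutative domain.*

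1. *If $\operatorname{char}k=p>0$, the quotient division ring of $B$ has dimension $p^{2s}$ over its centre, for some $s\ge0$.*
2. *If $\operatorname{char}k=0$, every action of a semisimple Hopf algebra on $B$ factors through a group action. The action need not preserve the filtration.*

Part 2 removes the hypothesis of "PI reductions" from a theorem of Etingof and Walton, and answers the question in [EW, Remark 1.4].

**Method.** Gavarini's global quantum duality principle [Ga] rests on Drinfeld's rescaling [Dr]
$$H^\vee=\sum_{n\ge0}\hbar^{-n}I^n,$$
where $I$ is the kernel of the counit modulo $\hbar$. Gavarini performs it globally, without completing in $\hbar$. We iterate this construction on a Rees algebra, replacing the counit by the action on a module.

In characteristic $p$, the iteration forces operators of negative degree to appear (§3). These turn a module satisfying a weak dimension inequality into one satisfying a strict inequality, and this yields a Bernstein-type inequality for one-sided modules (§4). A second rescaling transfers that inequality to bimodules (§5). Applying both results to the bimodule $B$ proves the theorem (§6).

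Several other ideas are borrowed. Jacobson's identity $\operatorname{ad}(x^{p^j})=\operatorname{ad}(x)^{p^j}$ is also the basic input in [Be]. Lemma 3.3 combines Siegel's pigeonhole argument with subadditivity on leading exponents, as in the work of Okounkov, Witt Nyström and Boucksom–Chen. Proposition 4.1 is modelled on Philippon's zero estimates. The use of a minimal seminorm in §5 follows Berkovich.

Until §6, all fields have characteristic $p$. The letter $q$ denotes a power of $p$, and $c,C$ denote positive constants that may change from line to line. For standard facts on noetherian rings, see [MR].

## 2. Preliminaries

### Admissible algebras

Let $A$ be an algebra over a field $K$, with finitely many generators $x_i$ of positive integer weights $w_i$. Let $A_N$ be the span of the words of weight at most $N$. Call $A$ *admissible* if $\operatorname{gr}A$ is commutative for this filtration.

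Admissible algebras are noetherian. They are closed under quotients, opposites, tensor products and field extension $A_E=A\otimes_KE$. Jacobson's identity gives
$$[x_i^q,A_N]\subseteq A_{N+qw_i-q}.\tag{1}$$

**Lemma 2.1.** *The algebra $B$ of Theorem A is admissible for suitable generators and weights.*

*Proof.* By the Artin–Tate lemma, the centre of $\operatorname{gr}B$ is a finitely generated graded algebra. Lift homogeneous generators of it to elements $x_i\in B$. Lift homogeneous module generators of $\operatorname{gr}B$ over it to elements $u_j\in B$. Then $F_n$ is spanned by the words $x^\alpha u_j$ of degree at most $n$.

Fix such an expression for each commutator of two generators. Its degree can be taken smaller than the sum of the two degrees, except that equality may occur for $[u_j,u_l]$. Choose an integer $a$ exceeding every $|\alpha|$ that occurs.

Give $x_i$ weight $2a\deg x_i+1$ and $u_j$ weight $2a\deg u_j+a$. An occurring word of degree $n$ has weight less than $2an+2a$. Hence every commutator of generators lowers weight. ∎

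### Growth

Let $A$ be admissible. We use the following standard facts.

**(G1)** Let $\Theta$ be a division $K$-algebra, and let $X\ne0$ be an $A\otimes\Theta$-module generated by a finite set $V$. Put $X_N=(A_N\otimes\Theta)V$. Then $\dim_\Theta X_N\asymp N^m$ for an integer $m$. Moreover, there are $m$ of the generators, say $y_1,\dots,y_m$, such that $\operatorname{gr}X$ is not a torsion $\Theta[y_1,\dots,y_m]$-module. Both claims follow by taking a basis of standard monomials for $\operatorname{gr}X$.

For $\Theta=K$ we write $m=\dim X$. Thus $\dim$ without a subscript means Gelfand–Kirillov dimension over the ground field of the acting algebra.

**(G2)** If $\dim Ax\ge m$, then $\dim_KA_Nx\ge cN^m$ for all $N\ge1$, where $c$ depends only on the weights. Indeed, the vectors $y^\alpha x$ given by (G1) are independent.

**(G3)** A finitely generated module of dimension at most $m$ has no infinite chain of submodules whose factors all have dimension $m$. This follows from (G2) and additivity of the multiplicity $\lim \dim_KX_N/N^m$.

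Call a nonzero cyclic module *critical* if all its proper quotients have smaller dimension. Its nonzero submodules then have the same dimension as it does. By (G3), every nonzero module contains a critical submodule whose dimension is least among its nonzero finitely generated submodules.

**(G4)** Suppose $A$ is prime. If a left ideal $L$ contains no regular element, then $\dim A/L=\dim A$. Indeed, by Goldie's theorem $A/L$ contains a copy of a nonzero left ideal, and such an ideal has full dimension.

### Endomorphisms

Call a nonzero module $X$ *monoform* if every homomorphism from a submodule of $X$ to $X$ is zero or injective. Critical modules are monoform. The next lemma is a form of the Johnson–Wong density theorem [JW].

**Lemma 2.2.** *A monoform module $X$ over any ring has an essential extension $\widetilde X$, with a division ring $\Delta=\Delta(X)$ of endomorphisms, such that $\widetilde X=\Delta X$ and, for $v,v_1,\dots,v_e\in\widetilde X$,*
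$$v\in\sum_i\Delta v_i\iff\bigcap_i\operatorname{ann}v_i\subseteq\operatorname{ann}v .$$

*Proof.* The module $X$ is uniform. So its injective hull $I$ has a local endomorphism ring $\mathcal E$, whose radical $J$ consists of the non-injective endomorphisms.

If $j\in J$ and $jX\ne0$, then $j\colon X\cap j^{-1}X\to X$ is neither zero nor injective. Hence $JX=0$. Put $\widetilde X=\mathcal EX$ and $\Delta=\mathcal E/J$.

If the inclusion of annihilators holds, the assignment $(v_1,\dots,v_e)\mapsto v$ extends to a homomorphism $I^e\to I$. The converse is clear. ∎

For a critical module $X=Ax$, define the integer $\beta(X)$ by
$$\dim_{\Delta(X)}\Delta(X)A_Nx\asymp N^{\beta(X)}.$$
It exists by (G1), does not depend on $x$, and satisfies $0\le\beta(X)\le\dim X$.

### Change of scalars

**Lemma 2.3.** *Let $K'=K(\zeta)$, and let $g\ne0$ lie in an $A_{K'}$-module. If $\dim A_{K'}g=m$, then $\dim Ag\le m+1$.*

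*Proof.* This is clear if $\zeta$ is algebraic. Otherwise put $S=\operatorname{gr}A$ and give $\zeta$ degree zero. Choose finitely many elements of $A[\zeta]$ that kill $g$ and whose symbols generate $\operatorname{gr}\operatorname{ann}_{A_{K'}}g$.

These symbols define a closed subset of $\operatorname{Spec}S[\zeta]$ whose generic fibre over the $\zeta$-line has dimension $m$. After inverting some nonzero $f\in K[\zeta]$, this subset has dimension at most $m+1$.

Let $A'=A[\zeta,\zeta']$ act with $\zeta'=1/f$. Order bidegrees first by weight in $A$ and then by total degree in $\zeta,\zeta'$. The leading forms of elements of $\operatorname{ann}_{A'}g$ span an ideal $I\subseteq S[\zeta,\zeta']$. Passing to leading forms does not raise Krull dimension, so $S[\zeta,\zeta']/I$ has dimension at most $m+1$.

Choose finitely many elements of $\operatorname{ann}_{A'}g$ whose leading forms generate $I$. Give $\zeta,\zeta'$ weight one, and multiply the weights of $A$ by a large integer. These leading forms then become symbols. Thus $\dim Ag\le\dim A'g\le m+1$. ∎

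**Lemma 2.4.** *Let $E\supseteq K$ be a field. Let $Z$ be an $A_E$-module whose nonzero cyclic submodules all have dimension $m$. For every finite-dimensional $K$-subspace $V\subseteq Z$ and every $N\ge1$,*
$$cN^m\dim_KV\le\dim_E(EV)\cdot\dim_K(A_NV),$$
*where $c>0$ depends only on the weights.*

*Proof.* We induct on $\dim_EEV$, and may assume $V\neq0$. Choose $y_1,\dots,y_m$ by (G1) for the module $A_EV$. The submodule $E[y]V$ of $\operatorname{gr}(A_EV)$ is not torsion, so it has a nonzero homomorphism $\varphi$ to $E[y]$.

Fix a monomial order, and let $\mu$ be the largest monomial occurring in $\varphi(V)$. Taking the coefficient of $\mu$ gives a nonzero $E$-linear map $\ell\colon EV\to E$.

Choose $v_i\in V$ such that the $\ell(v_i)$ form a $K$-basis of $\ell(V)$. The vectors $y^\alpha v_i$ are $K$-independent: in a relation, take the largest $y^\alpha$, apply $\varphi$, and read off the coefficient of $y^\alpha\mu$. Hence $cN^m\dim_K\ell(V)\le\dim_KA_NV$. Now apply the induction hypothesis to $V\cap\ker\ell$. ∎

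## 3. Iterated rescaling and operators of negative degree

Let $A$ be admissible of dimension $n$, and put $W=\sum_i w_i$. Let $M=Av_0$ and $M_j=A_jv_0$, so that $M_j=0$ for $j<0$. Define the *operator degree*
$$\delta(a)=\inf\{s\in\mathbb Z: aM_j\subseteq M_{j+s}\text{ for all }j\}\in\mathbb Z\cup\{-\infty\}.$$
Then $\delta(ab)\le\delta(a)+\delta(b)$, and $\delta\le N$ on $A_N$.

This function records the iterated Drinfeld rescaling. The Rees algebra $R=\bigoplus A_N\hbar^N$ acts on $\mathcal M=\bigoplus M_j\hbar^j$. If $I$ is the annihilator of $\mathcal M/\hbar\mathcal M$, then $R^\vee=\sum_l\hbar^{-l}I^l$ still acts on $\mathcal M$. Iterating adjoins exactly the elements $a\hbar^s$ with $\delta(a)\le s$.

By (1), the $q$-th powers of the generators of $R$ are central modulo $\hbar^q$. Finitely many rescalings cost only a bounded power of $\hbar$ in this congruence. The next lemma uses this.

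**Lemma 3.1.** *Let $\Phi\subset A$ be finite, with chosen integers $s(\phi)\ge\delta(\phi)$. There is a constant $\kappa$ with the following property.*

*Let $\psi$ be a linear combination of products $\phi_1\cdots\phi_l$ of elements of $\Phi$, each with $\sum s(\phi_i)\le s$. Let $0\le r\le q-\kappa$. If $\psi M_j\subseteq M_{j+s-r}$ for all $j<Wq$, then $\delta(\psi)\le s-r$.*

*Proof.* Choose $\kappa$ with $\phi\in A_{s(\phi)+\kappa}$ for all $\phi\in\Phi$. By (1), $\delta([x_i^q,\phi])\le s(\phi)+qw_i-r$. The Leibniz rule then gives
$$\delta([x_i^q,\psi])\le s+qw_i-r.$$
For $j\ge Wq$ we have $M_j=M_{j-1}+\sum_ix_i^qM_{j-qw_i}$. So $\psi M_j\subseteq M_{j+s-r}$ follows by induction on $j$. ∎

**Lemma 3.2.** *Let $U\subset A$ be a nonempty finite set on which $\delta<0$. Let $\sigma_l$ be the minimum of $-\delta$ on the products of $l$ elements of $U$. Then $\sigma_l/l\to\infty$.*

*Proof.* The sequence $\sigma_l$ is superadditive, so $\sigma_l/l$ has a limit $\lambda\in[1,\infty]$. Suppose $\lambda<\infty$.

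Fix $l$. Let $\Phi$ be the set of products of length $l$, with $s(\phi)=-\sigma_l$. For large $q$, put $j=\lceil Wq/\sigma_l\rceil$. Every product of length $lj$ kills $M_{Wq-1}$. By Lemma 3.1,
$$\sigma_{lj}\ge j\sigma_l+q-\kappa.$$
Dividing by $lj$ and letting $q\to\infty$ gives $\lambda\ge(1+1/W)\sigma_l/l$. Letting $l\to\infty$ gives a contradiction. ∎

**Lemma 3.3.** *Suppose $M$ is critical, $\beta(M)\ge1$, and $\dim M+\beta(M)\le n$. Then some non-nilpotent $\phi\in A$ has $\delta(\phi)<0$.*

*Proof.* Choose $z_1,\dots,z_n\in A$ whose symbols $\bar z_i$ are algebraically independent and have a common degree $h\ge1$. Call an element *good* if its symbol is a nonzero polynomial in the $\bar z_i$. Its *exponent* is the lexicographically largest exponent in that polynomial.

Products of good elements are good, and their exponents add. In particular, good elements are not nilpotent. A nontrivial linear combination of good elements with distinct exponents is good, and has one of those exponents.

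Suppose that $\delta\ge0$ on all good elements. For $\alpha\in\mathbb N^n$, let $f(\alpha)$ be the least value of $\delta$ on good elements of exponent $\alpha$. Then $f$ is subadditive and $0\le f(\alpha)\le h|\alpha|$. Put
$$\bar f(\alpha)=\lim_j f(j\alpha)/j=\inf_jf(j\alpha)/j.$$

*Step 1: counting restrictions.* Given $q$, let $H(s)$ be the dimension of the space of maps $M_{Wq}\to M$ induced by elements with $\delta\le s$. Such a map is determined by its values on a maximal $\Delta(M)$-independent subset of $M_{Wq}$, and these values lie in $M_{Wq+s}$. So there is a constant $C_1$ such that, whenever $q\le N$ and $s\le3nhN$,
$$H(s)\le C_1q^{\beta(M)}N^{\dim M}\le C_1qN^{n-1}.\tag{2}$$
Fix $0<\varepsilon<1$ with $2C_1\varepsilon<1$, and an integer $L>16nhp/\varepsilon$.

*Step 2: approximating $f$ with finitely many elements.* Choose $T$ such that $f(T\theta)\le T(\bar f(\theta)+1)$ for all $\theta\in\{L,\dots,2L-1\}^n$. For each such $\theta$, choose a good $\phi_\theta$ of exponent $T\theta$ with $\delta(\phi_\theta)=f(T\theta)$. Let $\Phi$ consist of the $\phi_\theta$ and the $z_i$, with $s(\phi_\theta)=f(T\theta)$ and $s(z_i)=h$. Let $\kappa$ be as in Lemma 3.1.

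Let $J$ be a large multiple of $LT$, and put $N=LJ$. Choose $q$ with $\varepsilon N/p<q\le\varepsilon N$, and put $r=\lfloor q/3\rfloor$. For large $J$ we have $2r\le q-\kappa$ and $4nhJ<r$.

Write each $\alpha\in\{N,\dots,2N-1\}^n$ as $J\theta+\rho$ with $0\le\rho_i<J$. Put
$$\psi_\alpha=\phi_\theta^{J/T}z^\rho,\qquad s_\alpha=(J/T)f(T\theta)+h|\rho| .$$
Then $\psi_\alpha$ is good of exponent $\alpha$, and $\delta(\psi_\alpha)\le s_\alpha$, with $0\le s_\alpha\le2nhN$.

The coordinates of $(J+J/L)\theta-\alpha$ lie in $[0,2J]$. Hence
$$J\bar f(\theta)\le f\big((J+J/L)\theta\big)\le f(\alpha)+2nhJ.$$
Therefore
$$s_\alpha\le J\bar f(\theta)+J+nhJ\le f(\alpha)+4nhJ<f(\alpha)+r.\tag{3}$$

*Step 3: pigeonhole.* Cover $[0,2nhN]$ by the intervals $(s-r,s]$, where $s$ runs over the multiples of $r$ in $[0,3nhN]$. By telescoping and (2),
$$\sum_s\big(H(s)-H(s-2r)\big)\le2C_1\varepsilon N^n<N^n .$$
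There are $N^n$ exponents $\alpha$. So for some $s$, more than $H(s)-H(s-2r)$ of them satisfy $s-r<s_\alpha\le s$.

A nontrivial combination $\psi$ of the corresponding $\psi_\alpha$ therefore agrees on $M_{Wq}$ with an element of operator degree at most $s-2r$. Lemma 3.1 gives $\delta(\psi)\le s-2r$.

But $\psi$ is good, and its exponent $\alpha$ is one of those just selected. Thus $f(\alpha)\le s-2r<s_\alpha-r$, contradicting (3). ∎

## 4. A Bernstein-type inequality

Let $A$ be admissible of dimension $n$, and let $\Sigma$ be an Ore set of regular elements such that $\Sigma^{-1}A$ is simple. Call a module *torsion-free* if the elements of $\Sigma$ act injectively on it.

Since $A$ is noetherian, every nonzero ideal meets $\Sigma$. So nonzero torsion-free modules are faithful. Essential extensions of torsion-free modules are torsion-free.

**Proposition 4.1.** *Let $M$ be a critical torsion-free module with $\dim M<n$ and $\dim M+\beta(M)\le n$. Then there is a critical torsion-free module $P$ with*
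$$\dim P\ge\dim M,\qquad\beta(P)\ge1,\qquad\dim P+\beta(P)<n.$$

*Proof.* If $\beta(M)=0$, faithfulness embeds $A$ in a finite direct sum of copies of $M$, contradicting $\dim M<n$. So Lemma 3.3 applies.

Define $\delta$ using $M=Av_0$, and put $\mathcal N=\{a:\delta(a)<0\}$. Choose a finite set $U\subset\mathcal N$ that contains a non-nilpotent element $\phi$ and satisfies $AU=A\mathcal N$.

Consider the critical torsion-free modules generated by a vector killed by $\mathcal N$. The module $M$ is one of them. Choose one, $P=Av$, of largest dimension $m$. Put $\Delta=\Delta(P)$ and
$$Z_l=\{\xi\in\widetilde P:U^l\xi=0\}.$$

*Step 1: $\dim_\Delta Z_1<\infty$.* Suppose not. The module $X=A/\operatorname{ann}(Z_1)$ embeds in a product of copies of $\widetilde P$ indexed by $Z_1$. Let $X'$ be its largest submodule of dimension at most $m$.

Every nonzero finitely generated submodule of $\widetilde P$ has dimension $m$. So by (G3), finitely many coordinate maps $X\to\widetilde P$ are jointly injective on $X'$. Their common kernel $X''\subseteq X$ is nonzero, by Lemma 2.2 and our supposition. Since $X''\cap X'=0$, it contains a critical submodule $P'$ of dimension greater than $m$.

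We have $\mathcal N^{j+1}A_j\subseteq\mathcal N$, so each vector of $X$ is killed by a power of $\mathcal N$. Hence $P'$ contains a nonzero vector killed by $\mathcal N$. The module it generates contradicts the choice of $P$.

*Step 2: $\dim_\Delta Z_l=O(l^{\,n-m})$.* List the words in $U$ of length less than $l$ as $\psi_1,\psi_2,\dots$, in order of nonincreasing length, ending with the empty word. Put
$$V_j=\{\xi\in Z_l:\psi_1\xi=\dots=\psi_j\xi=0\}.$$
This chain descends from $V_0=Z_l$ to $0$. All words longer than $\psi_j$ kill $V_{j-1}$, so $\psi_j$ embeds $V_{j-1}/V_j$ in $Z_1$. By Step 1, it suffices to bound the number of strict steps.

Put $T_j=\sum_{i\le j}A_l\psi_i\subseteq A_{Cl}$. If $\xi\in V_{j-1}\setminus V_j$, then $T_{j-1}\xi=0$, while $\dim_KA_l\psi_j\xi\ge cl^m$ by (G2). So each strict step gives $\dim_KT_j/T_{j-1}\ge cl^m$. Since $\dim_KA_{Cl}=O(l^n)$, there are $O(l^{n-m})$ strict steps.

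*Step 3.* If $j<\sigma_l$, then $U^lA_j\subseteq\mathcal N$, so $A_jv\subseteq Z_l$.

If $\beta(P)=0$, this gives $Z_l=\widetilde P$ for large $l$. Then $\phi^l=0$ by faithfulness, which is false. So $\beta(P)\ge1$.

By Lemma 3.2, we can choose $j=j(l)<\sigma_l$ with $j/l\to\infty$. Step 2 gives $j^{\beta(P)}=O(l^{n-m})$, and this forces $\beta(P)<n-m$. ∎

A module over a prime noetherian ring $B$ is called *torsion-free over $B$* if all regular elements of $B$ act injectively.

**Proposition 4.2.** *Let $B$ be a prime admissible $k$-algebra of dimension $d$, whose Goldie quotient ring $Q$ has centre $k$. Let $E\supseteq k$ be a field, and let $M$ be a critical $B_E$-module that is torsion-free over $B$. Then*
$$\dim M+\beta(M)\ge d.$$

*Proof.* Suppose not. Among all such pairs $(E,M)$ with $\dim M<d$ and $\dim M+\beta(M)\le d$, choose one with $m=\dim M$ largest.

The ring $Q\otimes_kE$ is simple. So Proposition 4.1 applies to $B_E$, with $\Sigma$ the regular elements of $B$. We may therefore assume that $\beta(M)\ge1$ and $m+\beta(M)<d$.

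Write $M=B_Eg$. Choose a tower of simple extensions $k=E_0\subseteq\dots\subseteq E_a$ inside $E$ such that $\operatorname{ann}g$ has generators defined over $E_a$. Let $m_i$ be the least dimension of a nonzero cyclic $B_{E_i}$-submodule of $M$.

Then $m_0=d$ by (G4), and $m_a\le m$. Lemma 2.3 gives $m_{i-1}\le m_i+1$. Hence $m_i=m+1$ for some $i$. Choose a critical $B_{E_i}$-submodule $M'=B_{E_i}g'$ of that dimension.

The space $(B_{E_i})_Ng'$ lies in the $\Delta(M)$-span of $O(N^{\beta(M)})$ of its own vectors. An element of $B_{E_i}$ that kills those vectors kills the whole space. By Lemma 2.2, the space also lies in their $\Delta(M')$-span. Thus $\beta(M')\le\beta(M)$.

Now $\dim M'=m+1<d$ and $\dim M'+\beta(M')\le d$. This contradicts the maximality of $m$. ∎

## 5. From bimodules to one-sided modules

**Proposition 5.1.** *Let $B$ be a prime admissible $k$-algebra of dimension $d\ge1$. Let $P$ be a critical $B\otimes B^{\mathrm{op}}$-module that is torsion-free over $B$ on both sides. Then there are a field $E\supseteq k$ and a critical right $B_E$-module $M$, torsion-free over $B$, with*
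$$\dim M+\beta(M)\le\dim P+\beta(P)-d.$$

The proof occupies this section. We degenerate the left action as in §3 while keeping the right action intact.

Write $P=B\omega B$, $P_N=B_N\omega B_N$ and $\gamma=\beta(P)$. Write the quotient ring of $B$ as $Q=\operatorname{Mat}_t(k)\otimes D$, with $D$ a division ring. Put
$$\mathbf P=P\otimes_BQ\supseteq P,\qquad\mathbf P_N=B_N\omega Q .$$
Regular elements of $B$ act injectively on the left of $\mathbf P$.

By (G1), $\eta(N):=\dim_D\mathbf P_N\asymp N^b$ for some $b$. Also, there are generators $y_1,\dots,y_b$ of $B$ such that $\operatorname{gr}\mathbf P$ is not torsion over the polynomial ring
$$\mathcal D=D^{\mathrm{op}}[y_1,\dots,y_b].$$
Let $\pi(N)\asymp N^b$ be the number of monomials $y^\alpha$ of weight at most $N$. In §§5.1–5.3, "torsion" without qualification refers to $\mathcal D$.

Put $\mathcal D_q=D^{\mathrm{op}}[y_1^q,\dots,y_b^q]$. Since $\mathcal D$ is free of finite rank over $\mathcal D_q$, comparing ranks gives
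$$\mathcal Df\cap\mathcal D_q\ne0\qquad(0\ne f\in\mathcal D).\tag{4}$$

### 5.1. Choosing the degeneration

A *gauge* is a function $\nu\colon\mathbf P\to\mathbb R\cup\{-\infty\}$, not identically $-\infty$, with $\nu(0)=-\infty$ and the following properties.

- **(a)** $\nu(\xi+\xi')\le\max(\nu(\xi),\nu(\xi'))$, and $\nu(\xi a)\le\nu(\xi)$ for $a\in Q$.
- **(b)** $\nu(u\xi)\le N+\nu(\xi)$ for $u\in B_N$.
- **(c)** $\nu\big(\sum_\alpha y^\alpha\xi d_\alpha\big)=N+\nu(\xi)$ whenever the $y^\alpha$ are distinct ordered monomials of weight $N$ and the $d_\alpha\in D$ are not all zero.

A function satisfying (a) and (b) has an associated graded module
$$G=\bigoplus_s\{\nu\le s\}/\{\nu<s\}$$
over $\operatorname{gr}B\otimes Q^{\mathrm{op}}$. Write $\bar\xi$ for the leading term of $\xi$ when $\nu(\xi)$ is finite. Condition (c) says that $G$ is torsion-free.

Given a gauge, homogeneous $\mathcal D$-independent elements $\bar\xi_i$ give $D$-independent vectors $y^\alpha\xi_i$. Since $\eta\asymp\pi$, the module $G$ has finite rank. In particular, the finite values of $\nu$ lie in finitely many cosets of $\mathbb Z$.

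For $u\in B$, put
$$|u|_\nu=\inf\{s:\nu(u\xi)\le s+\nu(\xi)\text{ for all }\xi\}.$$
If this is finite, then by discreteness $u$ induces a nonzero operator $\bar u$ of degree $|u|_\nu$ on $G$. These operators span a graded algebra $\Lambda\subseteq\operatorname{End}_Q(G)$, and they are exactly its nonzero homogeneous elements. Let $\Lambda_N$ be the span of the $\bar u$ with $u\in B_N$. Then $\Lambda_N\Lambda_{N'}\subseteq\Lambda_{N+N'}$. By (1),
$$\bar u\text{ commutes with }\mathcal D_q\quad\text{if }u\in B_N\text{ and }q>N-|u|_\nu.\tag{5}$$

**Lemma 5.2.** *There is a gauge with $\nu(\omega)=0$ for which $\Lambda$ has no nonzero nilpotent ideal.*

*Proof.* If $b=0$, take $\nu=0$ on all nonzero vectors. Then $\Lambda=B$, which is prime. Assume $b\ge1$.

*Existence of a gauge.* For $\xi\ne0$, let $\nu_0(\xi)=\min\{N:\xi\in\mathbf P_N\}$. Obtain $\nu_{j+1}$ from $\nu_j$ by subtracting $1$ on the vectors whose leading term is torsion. The torsion elements form a $\operatorname{gr}B\otimes Q^{\mathrm{op}}$-submodule, so (a) and (b) persist. Put $\nu=\inf_j\nu_j$.

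If $\nu(\xi)$ is finite, then the leading term of $\xi$ is non-torsion for all large $j$. This gives (c).

If $\xi$ has non-torsion leading term for $\nu_j$, then so does each vector $\sum y^\alpha\xi d_\alpha$ in (c). None of their values changes, so the leading term of $\xi$ is also non-torsion for $\nu_{j+1}$. Such a $\xi$ exists for $\nu_0$. Hence $\nu\not\equiv-\infty$.

*A minimal gauge.* Every gauge is finite on $\omega$, so we may normalize it by $\nu(\omega)=0$. The normalized gauges form a closed subset of the compact space $\prod_\xi[-\infty,\nu_0(\xi)]$. For fixed $\nu$, the condition $|\cdot|_{\nu'}\le|\cdot|_\nu$ is closed in $\nu'$. By compactness and Zorn's lemma, some normalized gauge $\nu$ has pointwise minimal $|\cdot|_\nu$.

*No nilpotent ideals.* Suppose that $\Lambda$ has a nonzero nilpotent ideal. Taking top homogeneous components and then a power, we obtain a nonzero graded ideal $\mathfrak n$ with $\mathfrak n^2=0$.

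Put $G'=\{g\in G:\mathfrak ng=0\}$. This is a graded $\Lambda\otimes Q^{\mathrm{op}}$-submodule containing $\mathfrak nG$. The quotient $G/G'$ is torsion-free. Indeed, suppose $fg\in G'$ with $0\ne f\in\mathcal D$, and let $\lambda\in\mathfrak n$. By (4) and (5), some nonzero $f'\in\mathcal Df$ commutes with $\lambda$. Then $f'\lambda g=0$, so $\lambda g=0$.

Let $\Gamma$ be the set of finite values of $\nu$. Choose $\epsilon>0$ such that distinct elements of $\Gamma+\Gamma-\Gamma$ differ by more than $2\epsilon$. Define $\nu'(\xi)=\nu(\xi)-\epsilon$ if $\bar\xi\in G'$, and $\nu'(\xi)=\nu(\xi)$ otherwise. Then $\nu'$ satisfies (a) and (c).

Let $|u|_\nu$ and $\nu(\xi)$ be finite. There are two cases.

- If $\bar u\bar\xi=0$, then $\nu(u\xi)\le|u|_\nu+\nu(\xi)-2\epsilon$.
- If $\bar u\bar\xi\ne0$, then it is the leading term of $u\xi$, and it lies in $G'$ whenever $\bar\xi$ does.

It follows that $|\cdot|_{\nu'}\le|\cdot|_\nu$. In particular, $\nu'$ satisfies (b).

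Now take $0\ne\bar u\in\mathfrak n$. In the second case, $\bar\xi\notin G'$ and $\bar u\bar\xi\in G'$. Hence $|u|_{\nu'}\le|u|_\nu-\epsilon$. After normalizing $\nu'$, this contradicts minimality. ∎

Fix this gauge from now on.

**Lemma 5.3.** *There are subspaces $L_N\subseteq\Lambda_N$ with $\dim_kL_N\ge cN^d$, and a constant $C_2$, such that $L_N$ commutes with $\mathcal D_q$ whenever $q>C_2N$.*

*Proof.* Let $u\in B_N$ be regular, and suppose $|u|_\nu\le-s$ for a positive integer $s$. The space $u\mathbf P_j\subseteq\mathbf P_{j+N}$ has $D$-dimension $\eta(j)$, and $\nu\le j-s$ on it. By (c), the vectors $y^\alpha\omega$ of weight in $(j-s,j]$ are $D$-independent modulo this space. Thus
$$\eta(j+N)-\eta(j)\ge\pi(j)-\pi(j-s).$$
Summing over $0\le j\le J$ gives $N\eta(J+N)\ge s\,\pi(J-s)$. Letting $J\to\infty$ gives $s\le CN$. So $|u|_\nu\ge-CN$ for all regular $u\in B_N$ with $N\ge1$.

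Lift a homogeneous system of parameters of $\operatorname{gr}B$ to $z_1,\dots,z_d\in B$. The ordered monomials in the $z_i$ of weight at most $N$ span a space of dimension at least $cN^d$. Each nonzero $u$ in this space has $\dim B/Bu<d$, so it is regular by (G4).

Let $L_N$ be the span of the corresponding operators $\bar u$. It has the same dimension as that space, and (5) gives the commutation. ∎

### 5.2. A monoform subquotient

By (4) and (5), the torsion elements of any $\Lambda\otimes Q^{\mathrm{op}}$-module form a submodule. Choose a longest chain of submodules from $0$ to $G$ with nonzero torsion-free factors. It exists because $G$ has finite rank. Every proper quotient of a factor is torsion, so each factor is monoform.

The elements of $\Lambda$ that kill all the factors form a nilpotent ideal, which is zero by Lemma 5.2. So there is a factor $X=G_2/G_1$ on which $L_N$ induces a space of operators of dimension at least $cN^d$ for infinitely many $N$.

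Put $\Delta=\Delta(X)$, and let $E$ be the centre of $\Delta$. From now on, $L_N$ denotes its image in $\operatorname{End}(\widetilde X)$. Thus
$$\dim_kL_N\ge cN^d\quad\text{for infinitely many }N.\tag{6}$$
The module $\widetilde X=\Delta X$ is uniform and is a sum of copies of $X$. Hence it too is torsion-free, and its proper quotients are torsion.

Let $\bar P_N\subseteq G$ be the span of the leading terms of elements of $P_N$. Let $X_N\subseteq X$ be the image of $\bar P_N\cap G_2$. Then
$$\Lambda_NX_{N'}B_N\subseteq X_{N+N'},\qquad\dim_kX_N=O(N^{\dim P}).$$
Clearing right denominators shows that some $X_N$ is nonzero.

**Lemma 5.4.** $\dim_\Delta\Delta X_N=O(N^\gamma)$.

*Proof.* Let $\mathcal I_j$ be the $D$-space of maps $P_N\to\mathbf P$ induced by $B_j\otimes Q^{\mathrm{op}}$.

The space $P_N$ lies in the $\Delta(P)$-span of at most $CN^\gamma$ of its own vectors. An element of $B\otimes B^{\mathrm{op}}$ that kills those vectors kills $P_N$. Clearing right denominators gives the same statement for $B\otimes Q^{\mathrm{op}}$. Therefore
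$$\dim_D\mathcal I_j\le CN^\gamma\eta(j+N).$$

Let $\bar{\mathcal I}_j$ be the $D$-space of maps $\bar P_N\to G$ induced by $\Lambda_j\otimes Q^{\mathrm{op}}$. Choose a basis of maps of the form $\bar u\otimes a$, with $u\in B_j$. The corresponding maps $u\otimes a$ are independent in $\mathcal I_j$, since the terms with largest $|u|_\nu$ in a relation would give a relation in $\bar{\mathcal I}_j$. So $\dim_D\bar{\mathcal I}_j\le\dim_D\mathcal I_j$.

Suppose $g_1,\dots,g_e\in\bar P_N\cap G_2$ have $\Delta$-independent images in $X$. By Lemma 2.2, for some $j_0$ there are $\tau_1,\dots,\tau_e\in\Lambda_{j_0}\otimes Q^{\mathrm{op}}$ such that $\tau_lg_i\in G_1$ exactly when $i\ne l$. Since $X$ is torsion-free, the maps $y^\alpha\tau_l$ are $D$-independent. Hence
$$e\,\pi(j-j_0)\le CN^\gamma\eta(j+N).$$
Letting $j\to\infty$ gives $e\le CN^\gamma$. ∎

Put $Y=\Delta\bigcup_NX_N$. It is nonzero, stable under $\Delta$, $\Lambda$ and the right action of $B$, and torsion-free over $B$. For each fixed $g\in Y$, the preceding bounds give
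$$\dim_k\Lambda_NgB_N=O(N^{\dim P}),\qquad\dim_\Delta\Delta\Lambda_NgB_N=O(N^\gamma).\tag{7}$$

### 5.3. Proof of Proposition 5.1

Regard $Y$ as a right module over the admissible $E$-algebra $B_E[y_1,\dots,y_b]$, whose central variables act by the operators $\bar y_i$. Let $m'$ be the least dimension of a nonzero cyclic submodule. Let $Y'$ be the submodule of vectors that generate a module of dimension at most $m'$.

Each operator in $\Delta\Lambda$ commutes with $B_E[y_1^q,\dots,y_b^q]$ for large $q$, and $B_E[y]$ is finite over this subalgebra. Hence $Y'$ is stable under $\Delta\Lambda$.

Choose a critical $B_E$-submodule $M=gB_E\subseteq Y'$ of least possible dimension $m$, and put $\beta=\beta(M)$. By this choice,
$$\text{every }B_E\text{-homomorphism }M\to Y'\text{ is zero or injective.}\tag{8}$$
We show that $M$ satisfies the required inequality.

**Step 1: $\dim_\Delta\Delta\Lambda_Ng=O(N^{\gamma-\beta})$.**

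Choose $v_1,\dots,v_s\in B_N$, with $s\ge cN^\beta$, such that the $gv_i$ are $\Delta(M)$-independent. By Lemma 2.2, there are $a_i\in B_E$ such that $gv_la_i=0$ exactly when $l\ne i$.

Suppose $\sum_l\tau_lgv_l=0$ with $\tau_l\in\Delta\Lambda_N$. Multiplying by $a_i$ shows that $\tau_i$ kills a nonzero element of $M$. By (8), $\tau_ig=0$. Thus $(\Delta\Lambda_Ng)^{\oplus s}$ embeds in $\Delta\Lambda_NgB_N$, and (7) gives the claim.

**Step 2: $\dim_EEL_N=O(N^{m'-m+\gamma-\beta})$.**

The quotient $\widetilde X/\Lambda gQ$ is torsion, and $\widetilde X$ has finite rank. So we can fix finitely many $\lambda_j\in\Lambda$ such that $\widetilde X/\sum_jk[y]\lambda_jgQ$ is torsion.

Let $q$ be the least power of $p$ exceeding $C_2N$. Among the vectors
$$y^\alpha\lambda_jg\qquad(0\le\alpha_i<q),$$
choose a maximal family of nonzero vectors $g_1,\dots,g_e$ for which the sum $\sum_l g_lB_E$ is direct. Each summand is isomorphic to $M$, by (8).

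All the $g_l$ lie in filtration degree $O(N)$ of the fixed $m'$-dimensional module $\sum_j\lambda_jgB_E[y]$. By (G2), $e\cdot cN^m=O(N^{m'})$. So $e=O(N^{m'-m})$.

Suppose $\tau\in\Delta L_N$ kills every $g_l$. By maximality of the family and (8), it kills all the displayed vectors. It commutes with $Q$ and with the $y_i^q$, so it kills $\sum_jk[y]\lambda_jgQ$. By (4) and torsion-freeness of $\widetilde X$, we get $\tau=0$. Thus the evaluation map
$$\Delta L_N\longrightarrow(\Delta\Lambda_{CN}g)^{\oplus e},\qquad\tau\longmapsto(\tau g_l)_l\tag{9}$$
is injective.

Operators that commute with $\Delta$ and are independent over its centre $E$ are also independent over $\Delta$. To see this, normalize one coefficient of a shortest relation to $1$ and take commutators with elements of $\Delta$. Hence $\dim_EEL_N=\dim_\Delta\Delta L_N$. The claim follows from (9) and Step 1.

**Step 3: $\dim_kL_N\le CN^{\dim P-m'}\dim_EEL_N$.**

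For $1\le l\le e$, put
$$V_l=\{\lambda g_l:\lambda\in L_N,\ \lambda g_1=\dots=\lambda g_{l-1}=0\}\subseteq\Lambda_{CN}g .$$
Filtering by the coordinates of the injective map (9) gives
$$\sum_l\dim_kV_l=\dim_kL_N,\qquad\sum_l\dim_EEV_l\le\dim_EEL_N .$$
Apply Lemma 2.4 to $V_l\subseteq Y'$ and the algebra $B^{\mathrm{op}}[y]$. Together with (7), it gives
$$N^{m'}\dim_kV_l\le CN^{\dim P}\dim_EEV_l,$$
with $C$ independent of $l$ and $N$. Summing over $l$ proves the claim.

Steps 2 and 3 give
$$\dim_kL_N=O\big(N^{\dim P+\gamma-m-\beta}\big).$$
Comparing with (6), we obtain $m+\beta\le\dim P+\gamma-d$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** By Lemma 2.1, $B$ is admissible, hence noetherian. Its prime radical is nilpotent and is a finite intersection of prime ideals. It therefore suffices to show that each prime quotient embeds in a finite-dimensional algebra over a field. Then $B$ satisfies a power of a standard identity.

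So let $B$ be prime, with quotient ring $Q$, and let $Z$ be the centre of $Q$. The subring $ZB\subseteq Q$ is a quotient of $B\otimes_kZ$. It is thus a prime admissible $Z$-algebra with quotient ring $Q$. Replacing $(k,B)$ by $(Z,ZB)$, we may assume that $Q$ has centre $k$.

Suppose that $d=\dim B\ge1$. The algebra $A=B\otimes_kB^{\mathrm{op}}$ is admissible of dimension $2d$. Let $\Sigma$ consist of the elements $s\otimes s'$ with $s,s'$ regular in $B$. The localization $\Sigma^{-1}A=Q\otimes_kQ^{\mathrm{op}}$ is simple.

The $A$-module $B$ is torsion-free. It is critical, because every nonzero ideal of $B$ contains a regular element. Moreover,
$$\dim B=d<2d,\qquad\dim B+\beta(B)\le2d.$$
Proposition 4.1 gives a critical bimodule $P$, torsion-free on both sides, with $\dim P+\beta(P)<2d$.

Proposition 5.1 then gives a critical right $B_E$-module $M$, torsion-free over $B$, with $\dim M+\beta(M)<d$. This contradicts Proposition 4.2 for $B^{\mathrm{op}}$.

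Hence $d=0$, and $B$ is finite-dimensional over $k$. ∎

**Proof of Corollary B.**

1. Etingof proved that a PI filtered deformation of a commutative domain over an algebraically closed field of characteristic $p$ has PI degree a power of $p$ [Et, Corollary 3.2]. Theorem A supplies the PI hypothesis.

2. Etingof and Walton proved this conclusion for algebras with *PI reductions* [EW, Theorem 1.2]. The condition is that, for an order $B_R$ over a finitely generated subring $R\subset k$, the algebras $B_R\otimes_R\overline{\mathbb F}_p$ are PI for all large $p$. They also show that such orders exist, and that the reductions have associated graded algebras $\operatorname{gr}(B_R)\otimes_R\overline{\mathbb F}_p$ [EW, §2.1]. These are finitely generated and commutative, so the condition always holds by Theorem A. ∎
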